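\documentclass[12pt,reqno]{amsart}
\usepackage{amsfonts,amssymb,amsmath,amsthm,mathrsfs,mathtools,enumitem}
\usepackage{fullpage}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theo}{{\sc Theorem}}[section]
\newtheorem{defn}[theo]{{\sc Definition}}
\newtheorem{cor}[theo]{{\sc Corollary}}
\newtheorem{lem}[theo]{{\sc Lemma}}
\newtheorem{prop}[theo]{{\sc Proposition}}
\theoremstyle{definition}
\newtheorem{rem}[theo]{{\it Remark}}
\numberwithin{equation}{section}
\allowdisplaybreaks

\newcommand{\R}{\mathbb{R}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\bP}{\overline{\mathcal{P}}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\hH}{\widehat{H}_{\hbar}}
\newcommand{\Op}{\operatorname{Op}_{\hbar}}
\newcommand{\bOp}{\overline{\operatorname{Op}}_{\hbar}}
\newcommand{\supp}{\operatorname{supp}}
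\newcommand{\ad}{\operatorname{ad}}
\newcommand{\step}[2]{\par\smallskip\noindent\underline{\emph{Step #1: #2:}}\ }

\title{Egorov's theorem through binary Coulomb collisions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove Egorov's theorem through collisions for Schr\"odinger operators with Coulomb singularities of either sign, including $N$-body Hamiltonians, in every dimension $d\geq2$. Semiclassical measures of arbitrary initial data follow the regularized classical flow through binary and simultaneous binary collisions, at all times including the collision times. An example shows that this fails after a triple collision. For one particle at a confining energy, we deduce that semiclassical measures of $o(\hbar)$-quasimodes are invariant probability measures, and we prove the converse when non-periodic orbits are dense. Lohr's characterization for eigenfunctions of the exact Coulomb operator is recovered and extended to $d=2$. The main tools are the Runge--Lenz operator, a virial estimate, and the superposition principle.
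\end{abstract}
\maketitle

\section{Introduction}
This article concerns the classical limit of the operator
\begin{equation}\label{eq:operator}
\hH\coloneqq-\frac{\hbar^2}{2}\Delta+V\quad\text{on }L^2(\R^n),\qquad V(x)\coloneqq W(x)+\sum_{\alpha}V_\alpha\big(y_\alpha(x)\big),\qquad 0<\hbar\leq1.
\end{equation}
Here $W$ is real, smooth and bounded below, and $\alpha$ runs over a finite set whose elements we call \emph{pairs}. Each $y_\alpha:\R^n\to\R^d$, $d\geq2$, is an affine map whose linear part $\ell_\alpha$ satisfies $\ell_\alpha\ell_\alpha^T=\mathrm{Id}$. The pair potentials are
\begin{equation}\label{eq:pair}
V_\alpha(y)=-\frac{Z_\alpha}{|y|}+w_\alpha(y),\qquad Z_\alpha\in\R\setminus\{0\},\qquad |\partial^\nu w_\alpha(y)|\leq C|y|^{-|\nu|}\ \text{ for }|\nu|\leq2,
\end{equation}
with $w_\alpha$ real and smooth on $\R^d\setminus\{0\}$. We define $\hH$ as a sum of quadratic forms (see \eqref{eq:hardy}) and put $U_\hbar(t)\coloneqq e^{-it\hH/\hbar}$.

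The \emph{one-particle case} is $n=d$, $y_\alpha=x-s_\alpha$, with distinct centres $s_\alpha$. It includes the hydrogen atom, several fixed nuclei, Yukawa potentials, and singularities $f(x)/|x-s|$ with $f$ smooth and $f(s)\neq0$. The $N$-body problem with arbitrary masses and charges also has the form \eqref{eq:operator} in mass-weighted coordinates. There $y_\alpha$ is a multiple of $x_i-x_j$, or of $x_i-s$ for a fixed nucleus $s$.

The classical Hamiltonian $H(x,\xi)\coloneqq|\xi|^2/2+V(x)$ is smooth on
\[
\cP\coloneqq\{(x,\xi)\in T^*\R^n\mid y_\alpha(x)\neq0\text{ for all }\alpha\}.
\]
Its vector field $X_H\coloneqq\xi\cdot\partial_x-\nabla V\cdot\partial_\xi$ is in general incomplete because of collisions, so we enlarge $\cP$. For one pair, with position $y\neq0$ and momentum $\eta$ (we drop the index $\alpha$), set
\begin{equation}\label{eq:vars}
r\coloneqq|y|,\quad v\coloneqq r\eta,\quad k\coloneqq\frac{|\eta|^2}{2}-\frac Zr+w(y),\quad R\coloneqq|\eta|^2y-(y\cdot\eta)\eta-\frac{Zy}{r}.
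\end{equation}
Thus $k$ is the energy of the pair and $R$ is its Runge--Lenz vector. Let $\cK_\alpha$ be the closure in $\R^{3d+1}$ of the set of all values of $\sigma\coloneqq(y,v,k,R)$. We have
\begin{equation}\label{eq:constraints}
|v|^2=2Zr+2(k-w)r^2,\qquad|R|^2=Z^2+2(k-w)|y\wedge\eta|^2 .
\end{equation}
Hence taking the closure adds nothing if $Z<0$. If $Z>0$, it adds the \emph{collision points} $(0,0,k,R)$ with $k\in\R$ and $|R|=Z$, each of which is a limit of radial states.

Call $x_*\in\R^n$ a \emph{binary configuration} if $\ell_\alpha\ell_{\alpha'}^T=0$ for all distinct $\alpha,\alpha'$ in the (possibly empty) set $\cI\coloneqq\{\alpha\mid y_\alpha(x_*)=0\}$. In the $N$-body problem this allows any number of disjoint pairs to collide at once. In the one-particle case every configuration is binary. Complete $(y_\alpha)_{\alpha\in\cI}$ to orthonormal affine coordinates $((y_\alpha),z)$, with dual momenta $((\eta_\alpha),\zeta)$. A \emph{chart} is a product $\Omega$ of balls in these coordinates, centred at $x_*$, on whose closure no other $y_\alpha$ vanishes. We then have
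\begin{equation}\label{eq:chart}
V=\sum_{\alpha\in\cI}V_\alpha(y_\alpha)+W^\sharp\quad\text{on }\Omega,\qquad W^\sharp\in C_c^\infty(\R^n;\R).
\end{equation}
The \emph{regularized phase space} $\bP$ lies over the binary configurations. Over $\Omega$, it is the part of $\prod_{\alpha\in\cI}\cK_\alpha\times T^*\R^{n-d|\cI|}$ with base point in $\Omega$, and these pieces agree on overlaps. The space $\bP$ is locally compact, contains $\cP$ as a dense open set, and $H$ extends continuously to it.

A \emph{regularized trajectory} is a continuous curve in $\bP$ that lies in $\cP$ and solves Hamilton's equations except at isolated times. These curves form a continuous local flow $\Xi^t:\cD_t\to\cD_{-t}$, where the open set $\cD_t\subset\bP$ consists of the points whose trajectory exists up to time $t$ (Proposition \ref{prop:flow}). For $V=-1/|x|$, both $k$ and $R$ are constant, so a colliding orbit returns along its own line. This is Moser's regularization \cite{M70}.

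\subsection{Statement of Results}
We write $\Op$ for the semiclassical Weyl quantization. Between operators, $o(1)$ refers to the norm on $L^2(\R^n)$ as $\hbar\to0$.

\begin{theo}\label{theo:1}
There are operators $\bOp(a)$, $a\in C_0(\bP)$, with the following properties.
\begin{enumerate}[label=\textup{(\roman*)}]
\item Modulo $o(1)$, the map $a\mapsto\bOp(a)$ is linear, multiplicative, and takes $\overline a$ to the adjoint. Moreover $\limsup_{\hbar\to0}\|\bOp(a)\|\leq\sup|a|$.
\item $\bOp(a)=\Op(a)+o(1)$ for $a\in C_c^\infty(\cP)$.
\item $\phi(x)\bOp(a)=\bOp(\phi a)+o(1)$ for bounded continuous $\phi$ on $\R^n$.
\item For $t\in\R$ and $a\in C_c(\cD_{-t})$,
\[
U_\hbar(-t)\,\bOp(a)\,U_\hbar(t)=\bOp(a\circ\Xi^t)+o(1),
\]
where $a\circ\Xi^t$ is extended by zero outside $\cD_t$.
\end{enumerate}
These properties determine $\bOp$ modulo $o(1)$.
\end{theo}

The construction of $\bOp$ does not use the dynamics: it starts from the explicit operators \eqref{eq:gen}. By (i), any sequence of unit vectors $u_\hbar$, $\hbar=\hbar_j\to0$, has a subsequence along which
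\[
\langle\bOp(a)u_\hbar,u_\hbar\rangle\to\int_{\bP}a\,d\mu\qquad\text{for all }a\in C_0(\bP),
\]
where $\mu\geq0$ has mass at most $1$. We call $\mu$ the \emph{regularized measure} of the subsequence. By (ii), it agrees on $\cP$ with the usual semiclassical measure. Its remaining part records the energy and direction of the mass that is colliding.

\begin{cor}\label{cor:transport}
Let $u_\hbar$ have regularized measure $\mu_0$, and let $t\in\R$.
\begin{enumerate}[label=\textup{(\alph*)}]
\item Every regularized measure $\mu_t$ of $U_\hbar(t)u_\hbar$ satisfies $\mu_t|_{\cD_{-t}}=\Xi^t_*(\mu_0|_{\cD_t})$. If $\mu_0(\cD_t)=1$, then the whole sequence has the measure $\Xi^t_*\mu_0$, and $|U_\hbar(t)u_\hbar|^2dx$ converges narrowly to its projection on $\R^n$.
\item In the one-particle case, $\cD_t=\bP$ for all $t$. Moreover $\mu_0(\bP)=1$ whenever the measures $|u_\hbar|^2dx$ are tight and $\|\hH u_\hbar\|$ is bounded.
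\item Consider three particles with the centre of mass removed, or two particles and a fixed centre. Assume that $W=w_\alpha=0$ and that all three pairs interact. Then every point of nonzero total angular momentum lies in $\cD_t$ for all $t$.
\end{enumerate}
\end{cor}

Thus the classical limit is global in time for one particle, and for the helium atom or the Newtonian three-body problem away from zero angular momentum. The restriction to binary collisions cannot be dropped.

\begin{prop}\label{prop:triple}
Let $V(x_1,x_2)=|x_1-x_2|^{-1}-\frac14|x_1|^{-1}-\frac14|x_2|^{-1}$ on $\R^{2d}$. There are two sequences of unit vectors with the same semiclassical measure $\delta_{\rho_0}$, $\rho_0\in\cP$, whose position densities at time $2$ converge to different Dirac masses. The trajectory of $\rho_0$ ends in a triple collision at time $1$.
\end{prop}

We turn to stationary states of one particle. If $E<\liminf_{|x|\to\infty}V(x)$, then $\overline{\Sigma_E}\coloneqq\{H=E\}\subset\bP$ is compact. An \emph{$o(\hbar)$-quasimode of energy $E$} is a sequence of unit vectors with $\|(\hH-E_\hbar)u_\hbar\|=o(\hbar)$ and $E_\hbar\to E$. Let $S(1)$ be the class of smooth symbols all of whose derivatives are bounded.

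\begin{theo}\label{theo:2}
In the one-particle case, let $E<\liminf_{|x|\to\infty}V(x)$.
\begin{enumerate}[label=\textup{(\alph*)}]
\item Every $o(\hbar)$-quasimode of energy $E$ has a subsequence along which
\[
\langle\Op(a)u_\hbar,u_\hbar\rangle\to\int a\,d\mu\qquad\text{for all }a\in S(1),
\]
where $\mu$ is a $\Xi^t$-invariant probability measure on $\overline{\Sigma_E}$ with $\mu(\cP)=1$.
\item If the points that are neither periodic nor stationary are dense in $\overline{\Sigma_E}$, then every invariant probability measure on $\overline{\Sigma_E}$ arises in this way.
\item If $V=-1/|x|$, then every invariant probability measure on $\overline{\Sigma_E}$ arises from a sequence of exact eigenfunctions.
\end{enumerate}
\end{theo}

\begin{rem}
The width $o(\hbar)$ in (a) is sharp, since the beams \eqref{eq:beam} are $O(\hbar)$-quasimodes whose measures are not invariant. Some hypothesis is also needed in (b). Let $d$ be even, let $V=-j/|x-s_j|$ near $s_j$ for $j=1,2$, and take $E$ so negative that $\{V\leq E\}$ consists of two small balls. If an $o(\hbar)$-quasimode charged both balls, cutting it off in the forbidden region would give $o(\hbar)$-quasimodes of two exact Coulomb operators. By \eqref{eq:spectrum} and scaling, $j/(\hbar\sqrt{-2E_\hbar})=N_j+\frac{d-1}{2}+o(1)$ with integers $N_j$. Then $N_2-2N_1=\frac{d-1}{2}+o(1)$, which is impossible.
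\end{rem}

The strategy for Theorem \ref{theo:1} is the following. A virial estimate bounds the time integral of the kinetic energy near a binary collision. The commutators of $\hH$ with localized versions of the pair energy and the Runge--Lenz operator cost only one momentum. So these observables, and all polynomials in them, evolve with square-integrable time derivative, uniformly in $\hbar$. This gives the Liouville equation for an algebra of test functions that separates the collision points. The superposition principle then represents the measure by curves, and these curves are regularized trajectories.

The closest earlier work is that of Lohr \cite{L23,L26}. For eigenfunctions of $-\frac{\hbar^2}{2}\Delta-\frac1{|x|}$ with $d\geq3$, he proved that the semiclassical measures are exactly the invariant probability measures, with test symbols in $S(1)$ that extend smoothly to $\overline{\Sigma_E}$. His proof uses the Fock map to reduce to the theorem of Jakobson and Zelditch on the sphere \cite{JZ99}, so it relies on the exact potential. Parts (a) and (c) of Theorem \ref{theo:2} contain this result. The parts of that theorem that are new are the general potentials, the quasimodes, the case $d=2$, and the full class $S(1)$.

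For one particle in $\R^3$, the Kustaanheimo--Stiefel map was used by G\'erard and Knauf \cite{GK91} to propagate frequency sets, by Keraani \cite{K05} to propagate semiclassical measures away from the points that are colliding at the initial or final time, and by Castella, Jecko and Knauf \cite{CJK08} to prove resolvent estimates. As explained in \cite{L26}, removing this exclusion is the problem raised in \cite[Remark 1.11]{K05}, and \cite{L26} solves it for exact Coulomb eigenfunctions. Corollary \ref{cor:transport} removes it for the time-dependent equation and general data.

For many particles with \emph{repulsive} Coulomb interactions, the Liouville equation was derived in \cite{AFG10}; see also \cite{AFFGP11}. We know of no earlier result on the classical limit through attractive collisions of interacting many-body systems. Measure transport methods were used to identify limits of quantum dynamics in \cite{AFFGP11,AN15}, and we borrow that idea. Our method gives no rate of convergence.

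\subsection{Background: The regularized flow}
Binary collisions are classically regularizable. For simultaneous ones in the Newtonian problem see \cite{E90}, for the forced Kepler problem see \cite{BOZ19}, and for the failure at triple collisions see \cite{M74}. We need a version for the potentials \eqref{eq:pair} in the topology of $\bP$, so we give a proof. It uses the equations of Sperling and Burdet \cite{S69,B69}.

Consider one attractive pair under an additional continuous force $F(t)$, with $|F|\leq M$:
\begin{equation}\label{eq:forced}
\ddot y=-Zy/r^3-\nabla w(y)+F(t).
\end{equation}
In the time $s$ defined by $ds=dt/r$, with $'=d/ds$, the variables \eqref{eq:vars} satisfy
\begin{equation}\label{eq:SB}
\begin{gathered}
y'=v,\qquad v'=2(k-w)y-R+r^2(F-\nabla w),\qquad k'=v\cdot F,\\
R'=\Lambda(F-\nabla w),\qquad t'=r,\qquad\text{where }\Lambda f\coloneqq2(v\cdot f)y-(y\cdot f)v-(y\cdot v)f.
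\end{gathered}
\end{equation}
The right sides extend continuously to $\cK$. Fix a collision point $\sigma_*=(0,0,k_*,R_*)$ and put $e\coloneqq-R_*/Z$. Let $\cN$ be a closed ball in $\cK$ around $\sigma_*$, so small that
\begin{equation}\label{eq:convex}
e\cdot v'\geq Z/2\quad\text{on }\cN .
\end{equation}
Let $\cN'$ be the concentric ball of half the radius. By a \emph{solution} of \eqref{eq:forced} we mean a continuous curve in $\cK$ that satisfies the equation except at isolated collision times.

\begin{lem}\label{lem:forced}
There are $T_0,C>0$ such that the following holds for $T\leq T_0$. Each $\sigma(0)\in\cN'$ is the initial point of a solution on $[0,T]$. Every such solution stays in $\cN$ and satisfies $\|\dot y\|_{L^2(0,T)}\leq CT^{1/6}$. Let $\sigma,\tilde\sigma$ be two such solutions, with forces satisfying also $\|\dot F\|_{L^2},\|\dot{\tilde F}\|_{L^2}\leq M$. Then
\[
\|y-\tilde y\|_{L^2}\leq C\delta,\qquad\sup|\sigma-\tilde\sigma|\leq C\delta^{1/3},\qquad\delta\coloneqq|\sigma(0)-\tilde\sigma(0)|+T^{1/6}\|F-\tilde F\|_{L^2}.
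\]
\end{lem}
\begin{proof}
\step{1}{A priori bounds and existence}
While a solution is in $\cN$, \eqref{eq:convex} and the boundedness of $v$ show that $s=\int dt/r$ is finite. So $\sigma$ solves \eqref{eq:SB} and is Lipschitz in $s$. Since $(e\cdot y)''\geq Z/2$, we have
\[
t(s_2)-t(s_1)\geq\int_{s_1}^{s_2}|e\cdot y|\,ds\geq c(s_2-s_1)^3 .
\]
Hence $\sigma$ is uniformly $\frac13$-H\"older in $t$, and it stays in $\cN$ for a time $T_0$. The interval $[0,T]$ has $s$-length $S\leq CT^{1/3}$. As $|v|^2\leq Cr$, we get $\int|\dot y|^2dt=\int|v|^2r^{-1}ds\leq CS$.

For existence, follow the ordinary equation up to a first collision, where $\sigma$ has a limit $(0,0,k,R)$. This point is the limit of the outgoing radial states of energy $k$ at $y=-\epsilon R$. These have $e\cdot v>0$, so by \eqref{eq:convex} their solutions do not collide while in $\cN$. By Arzel\`a--Ascoli, a subsequence converges to a solution of \eqref{eq:SB} in $\cK$ starting at $(0,0,k,R)$. The limit does not collide again in $\cN$, by \eqref{eq:convex}.

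\step{2}{A Lipschitz bound}
Write \eqref{eq:SB} as $\sigma'=\mathcal V(\sigma)+\mathcal B(\sigma)F(t)$. The matrix $\mathcal B$ is polynomial, and $|\mathcal B|\leq C\sqrt r$ on $\cN$. We claim that $\mathcal V$ is Lipschitz on $\cN$. By \eqref{eq:pair}, this is clear for all terms except $\Lambda\nabla w=\mathsf M(y)v$, where $|\mathsf M|\leq C$ and $|\nabla\mathsf M|\leq C/r$.

From $R\cdot v=-Z\,y\cdot\eta$ and \eqref{eq:constraints} one obtains
\[
2Z^2y=|v|^2R-2(R\cdot v)v-2(k-w)r(rR+2Zy).
\]
For two points of $\cN$ with $0<r\leq\tilde r$, this gives $|y-\tilde y|\leq C\sqrt{\tilde r}\,|\sigma-\tilde\sigma|$. Therefore
\[
|v|\,|\mathsf M(y)-\mathsf M(\tilde y)|\leq C\sqrt r\,|y-\tilde y|/\tilde r\leq C|\sigma-\tilde\sigma|,
\]
which proves the claim (if $r=0$, then $v=0$).

\step{3}{Stability}
By symmetry, assume $S\leq\tilde S$. Let $\Delta$ be the maximum of $|\sigma-\tilde\sigma|+|t-\tilde t|$ at equal values of $s\in[0,S]$. Regard $\tilde t$ as a function of $t=t(s)\in[0,T]$. For $f\in H^1(0,T)$, the difference $|f(t)-f(\tilde t)|$ is at most the integral of $|\dot f|$ over $[t-\Delta,t+\Delta]\cap[0,T]$. Hence
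\begin{equation}\label{eq:shift}
\|f(t)-f(\tilde t)\|_{L^2(0,T)}\leq2\Delta\|\dot f\|_{L^2}.
\end{equation}
By Cauchy--Schwarz, $dt=r\,ds$, and \eqref{eq:shift} with $f=\tilde F$,
\[
\int_0^S|\mathcal B(\sigma)|\,|F(t)-\tilde F(\tilde t)|\,ds\leq CS^{1/2}\big(\|F-\tilde F\|_{L^2}+2M\Delta\big).
\]
By Step 2, the other terms in the difference of the two systems contribute at most $CS\Delta$. After shrinking $T_0$, we get $\Delta\leq C\delta$. The two estimates now follow from \eqref{eq:shift} with $f=\tilde y$ and from the H\"older bound in Step 1.
\end{proof}

\begin{prop}\label{prop:flow}
Every point of $\bP$ lies on a unique maximal regularized trajectory. These trajectories define a continuous flow $\Xi$ on an open subset of $\R\times\bP$. A trajectory with finite lifetime leaves every compact subset of $\bP$.
\end{prop}
\begin{proof}
As for ordinary differential equations, it suffices to prove existence, uniqueness and continuous dependence for a short time, uniformly near a given collision point. By time reversal we may take $t\geq0$. Use a chart centred at the base point. By \eqref{eq:chart}, each $y_\alpha$ must solve \eqref{eq:forced} with $F=-\nabla_{y_\alpha}W^\sharp(x(t))$, and $\ddot z=-\nabla_zW^\sharp(x(t))$.

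Fix the initial point, with position $x_0$. The set of paths $x\in H^1(0,T)$ with $x(0)=x_0$ and $\|\dot x\|_{L^2}\leq1$ is complete in the $L^2$ metric. For small $T$ these paths stay in $\Omega$. Insert such a path in the forces and solve the resulting decoupled equations. By Lemma \ref{lem:forced}, this is a contraction of the set into itself for small $T$. Its fixed point is a regularized trajectory. The a priori bound in the lemma shows that every regularized trajectory is a fixed point, and the two stability estimates give continuous dependence.
\end{proof}

\subsection{Background: Local observables and superposition}\label{subsec:local}
Let $p\coloneqq-i\hbar\nabla$, and let $p_\alpha$ be its component in the variable $y_\alpha$. Integrating $\operatorname{div}(y/r)=(d-1)/r$ against $|\psi|^2$ gives
\begin{equation}\label{eq:hardy}
\|r_\alpha^{-1/2}\psi\|^2\leq2\hbar^{-1}\|\psi\|\,\|p_\alpha\psi\|,
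\end{equation}
so the form sum in \eqref{eq:operator} is well defined. For $V=-1/|x|$, the negative spectrum consists of the eigenvalues (see \cite{BI66})
\begin{equation}\label{eq:spectrum}
-\tfrac12\hbar^{-2}\big(N+\tfrac{d-1}{2}\big)^{-2},\qquad N=0,1,\ldots.
\end{equation}
We use freely the Weyl calculus, including $\|\Op(a)\|\leq\sup|a|+o(1)$ for $a\in S(1)$ \cite[Chapters 4 and 13]{Z12}.

Fix a chart. If the variable $z$ is present, treat it as an extra index $\alpha=0$, with $y_0=z$, $V_0=0$ and $k_0=|\zeta|^2/2$. The operators $K_\alpha\coloneqq\frac12p_\alpha^2+V_\alpha(y_\alpha)$ on $L^2(\R^n)$ are self-adjoint and commute. Put
\[
H^\sharp\coloneqq\sum_\alpha K_\alpha+W^\sharp,\qquad G_\alpha\coloneqq(K_\alpha+i)^{-1},\qquad G\coloneqq\prod_\alpha G_\alpha,\qquad g\coloneqq\prod_\alpha(k_\alpha+i)^{-1}.
\]
The \emph{chart coordinates} are the components of $z$, $\zeta$, and $y_\alpha$, $r_\alpha^2\eta_\alpha$, $k_\alpha$, $R_\alpha$ for $\alpha\in\cI$. They are continuous and separate the points of $\bP$ over $\Omega$.

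Let $\vartheta(y_\alpha)$ be a real test function equal to $1$ on the corresponding ball of $\Omega$. We quantize a chart coordinate $c$ by an operator $\widehat c$. Dropping the index $\alpha$, these are
\begin{equation}\label{eq:quant}
\begin{gathered}
\widehat y_j\coloneqq\vartheta y_j,\qquad\widehat{r^2\eta_j}\coloneqq\tfrac12(\vartheta r^2p_j+p_j\vartheta r^2),\qquad\widehat k\coloneqq K,\\
\widehat R_j\coloneqq\sum_{l,m}p_l\,\vartheta e_{lm}\,p_m-\frac{Z\vartheta y_j}{r},\qquad e_{lm}\coloneqq y_j\delta_{lm}-\tfrac12(y_l\delta_{jm}+y_m\delta_{jl}),
\end{gathered}
\end{equation}
together with $\widehat z_j\coloneqq\vartheta z_j$, $\widehat\zeta_j\coloneqq p_{0,j}$ and $\widehat1\coloneqq1$. Where $\vartheta=1$, $\widehat R_j$ is Pauli's Runge--Lenz operator \cite{P26}. It commutes with $\frac12p^2-Z/r$ as a differential operator on $y\neq0$.

A \emph{chart cutoff} is a real function $\chi=\prod_\alpha\chi_\alpha(y_\alpha)\in C_c^\infty(\Omega)$ such that $\chi_\alpha$ is constant near $0$ for each $\alpha\in\cI$. For $c$ a chart coordinate or $c=1$, define
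\begin{equation}\label{eq:gen}
B_c\coloneqq\chi\,G^*\,\widehat c\,G\chi,\qquad b_c\coloneqq\chi^2|g|^2c.
\end{equation}
Over $\supp\chi$ we have $|c|\leq C(1+\max_\alpha|k_\alpha|)$, and the sets where all $k_\alpha$ are bounded are compact. Hence $b_c\in C_0(\bP)$.

\begin{defn}\label{def:adm}
Let $J$ be a compact interval, and write $\|\cdot\|_J$ for the norm of $L^2(J\times\R^n)$.
\begin{itemize}
\item A \emph{wave} is a family $u=u_\hbar(t)$ such that $U_\hbar(-t)u(t)$ is bounded in $H^1(J;L^2)$. Its \emph{source} is $f\coloneqq(\partial_t+\frac i\hbar\hH)u$, so $\|f\|_J$ is bounded.
\item A family $u$ is \emph{tight} if for each $\epsilon>0$ there is $a\in C_c^\infty(\cP;[0,1])$ with $\limsup_{\hbar\to0}\|(1-\Op(a))u\|_J\leq\epsilon$.
\item A uniformly bounded family of operators $B$ is \emph{admissible}, with \emph{symbol} $b\in C^\infty(\cP)$, if it maps waves to tight waves for every $J$, and $\Op(a)B=\Op(ab)+o(1)$ for all $a\in C_c^\infty(\cP)$.
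\end{itemize}
\end{defn}

Admissible families form an algebra, on which the symbol is linear and multiplicative. The main technical fact, Lemma \ref{lem:adm} below, is that $B_c$ is admissible with symbol $b_c$. We also need the following theorem.

\begin{theo}[Superposition principle, {\cite[Theorem 8.2.1]{AGS08}}]\label{theo:super}
Let $(\nu_t)_{t\in J}$ be a narrowly continuous family of probability measures on $\R^N$. Suppose $\partial_t\nu_t+\operatorname{div}(\mathbf v\nu_t)=0$ in distributions, where $\mathbf v$ is Borel and $\int_J\int|\mathbf v|^2d\nu_t\,dt<\infty$. Then there is a probability measure $\mathbb P$ on $C(J;\R^N)$, carried by absolutely continuous curves with $\dot\gamma=\mathbf v(\gamma)$ almost everywhere, under which $\gamma(t)$ has law $\nu_t$ for every $t\in J$.
\end{theo}

\section{Proofs of Theorems \ref{theo:1}, \ref{theo:2}}

\subsection{Proof of Theorem \ref{theo:1}}\label{subsec:proof1}
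For $a\in C_c^\infty(\cP)$, put $A_a\coloneqq\tilde\chi\Op(a)\tilde\chi$. Here $\tilde\chi(x)$ is a real test function supported away from the collisions and equal to $1$ near the projection of $\supp a$. Then
\begin{equation}\label{eq:smooth}
A_a=\Op(a)+o(1),\qquad\tfrac i\hbar[\hH,A_a]=\Op(X_Ha)+o(1),
\end{equation}
so $A_a$ is admissible with symbol $a$. Let $\mathscr A$ be the algebra generated by all $A_a$ with $a$ real and all $B_c$, for all charts and chart cutoffs. The generators are self-adjoint, and they are admissible by Lemma \ref{lem:adm}. The symbols of the elements of $\mathscr A$ form a self-adjoint subalgebra of $C_0(\bP)$ that separates points and vanishes nowhere. By Stone--Weierstrass it is dense.

\step{1}{The quantization}
We claim that every admissible $B$ with symbol $b$ satisfies
\begin{equation}\label{eq:norm}
\limsup_{\hbar\to0}\|B\|\leq\sup|b|.
\end{equation}
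Choose unit vectors $u_\hbar$ with $\|Bu_\hbar\|\geq\|B\|-\hbar$, and let $\psi(t)\coloneqq BU_\hbar(t)u_\hbar$. As $\psi$ is a wave, $\|\psi(t)\|\geq\|B\|-\hbar-C\sqrt t$ for $0\leq t\leq1$. As $\psi$ is tight and $\Op(a)B=\Op(ab)+o(1)$, we have $\limsup\|\psi\|_{[0,\tau]}\leq\sqrt\tau\sup|b|$. Dividing by $\sqrt\tau$ and letting $\tau\to0$ proves \eqref{eq:norm}.

Bounded families of operators modulo $o(1)$ form a $C^*$-algebra with the norm $\limsup\|\cdot\|$. By \eqref{eq:norm}, the map sending the symbol of $B\in\mathscr A$ to the class of $B$ is a well-defined contractive $*$-homomorphism. Extend it to $C_0(\bP)$ by continuity, and let $\bOp(a)$ be a representative of the image of $a$. This gives (i) and (ii). Applying \eqref{eq:norm} to $B-B'$ with $B'\in\mathscr A$, we also find that
\begin{equation}\label{eq:identify}
B=\bOp(b)+o(1)\quad\text{whenever $B$ is admissible with symbol }b\in C_0(\bP).
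\end{equation}
If $\phi\in C_c^\infty(\R^n)$ and $B\in\mathscr A$, then $\phi B$ is admissible by Lemma \ref{lem:adm}. The range of $B$ is supported in a fixed compact set, so (iii) follows from \eqref{eq:identify} and uniform approximation.

\step{2}{The measures}
Let $u(t)=U_\hbar(t)u_\hbar$ for a sequence of unit vectors, and fix $J\ni0$. For $B\in\mathscr A$, let $f_B$ be the source of $Bu$. Then $\frac d{dt}\langle Bu,u\rangle=\langle f_B,u\rangle$ is bounded in $L^2(J)$. By Arzel\`a--Ascoli and density, after passing to a subsequence,
\[
\langle\bOp(a)u(t),u(t)\rangle\to\int a\,d\mu_t\qquad\text{uniformly on $J$, for all }a\in C_0(\bP).
\]
The limits are continuous in $t$. Put $dm\coloneqq d\mu_t\,dt$. For $B\in\mathscr A$ with symbol $b$ and $\epsilon>0$, tightness gives $a\in C_c^\infty(\cP)$ with
\begin{equation}\label{eq:tight}
\|(1-a)b\|_{L^2(m)}=\lim\|Bu-\Op(ab)u\|_J\leq\epsilon.
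\end{equation}
Since $a$ vanishes at the collision points, it follows that
\begin{equation}\label{eq:nomass}
\mu_t(\bP\setminus\cP)=0\quad\text{for almost every }t.
\end{equation}

\step{3}{The Liouville equation across collisions}
By \eqref{eq:smooth}, the identity
\begin{equation}\label{eq:liouville}
\frac d{dt}\int a\,d\mu_t=\int X_Ha\,d\mu_t
\end{equation}
holds for $a\in C_c^\infty(\cP)$. For such $a$, and $B\in\mathscr A$ with symbol $b$, we have
\[
\frac d{dt}\langle A_aBu,u\rangle=\big\langle\tfrac i\hbar[\hH,A_a]Bu,u\big\rangle+\langle A_af_B,u\rangle.
\]
Pass to the limit and apply \eqref{eq:liouville} to $ab\in C_c^\infty(\cP)$. This gives
\begin{equation}\label{eq:source}
\langle f_B,\Op(\overline a)u\rangle\to\int a\,X_Hb\,d\mu_t\qquad\text{as distributions in }t.
\end{equation}
Consequently $|\int a\,X_Hb\,dm|\leq\|a\|_{L^2(m)}\limsup\|f_B\|_J$ whenever $a$ is a finite sum of products of test functions of $t$ and test functions on $\cP$. By density and \eqref{eq:nomass}, $X_Hb\in L^2(m)$.

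Now let $B,B'\in\mathscr A$ have symbols $b,b'$. Then
\[
\frac d{dt}\langle Bu,B'u\rangle=\langle f_B,B'u\rangle+\langle Bu,f_{B'}\rangle.
\]
In the first term on the right, replace $B'u$ by $\Op(ab')u$ using \eqref{eq:tight}, apply \eqref{eq:source}, and let $\epsilon\to0$. The limit is $\int\overline{b'}X_Hb\,d\mu_t$. The second term is treated in the same way. Hence \eqref{eq:liouville} holds, in distributions, for every product $b\overline{b'}$ of two symbols.

\step{4}{Superposition}
Let $\Gamma\subset\bP$ be compact. Choose finitely many chart cutoffs such that the open set $O\subset\bP$ on which at least one of them is nonzero contains $\Gamma$. Let $\beta:\bP\to\R^N$ have as components all the corresponding products $b_1b_c=\chi^4|g|^4c$, including $c=1$.

Where $\chi\neq0$, the chart coordinates are ratios of components of $\beta$. So $\beta$ is injective and nonzero on $O$. It vanishes outside $O$, and $X_H\beta=0$ on $\cP\setminus O$. Since $\beta|_O\in C_0(O)$, it induces a homeomorphism from the one-point compactification of $O$ onto the compact set $\beta(O)\cup\{0\}$. Define
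\[
\nu_t\coloneqq\beta_*\mu_t+\big(1-\mu_t(\bP)\big)\delta_0,\qquad\mathbf v(\beta(\rho))\coloneqq X_H\beta(\rho)\quad\text{for }\rho\in O\cap\cP,
\]
and put $\mathbf v=0$ elsewhere. By Step 3, $\mathbf v\in L^2(d\nu_t\,dt)$, and $\frac d{dt}\int P\,d\nu_t=\int\nabla P\cdot\mathbf v\,d\nu_t$ for every polynomial $P$. Polynomials are $C^1$-dense on compact sets, so Theorem \ref{theo:super} applies.

Almost every curve $\gamma$ stays in $\beta(O)\cup\{0\}$. On an interval where $\gamma\neq0$, the curve $\rho(t)\coloneqq\beta^{-1}(\gamma(t))$ is continuous in $\bP$. By \eqref{eq:nomass} and Fubini, it lies in $\cP$ for almost every $t$. Its chart coordinates $c$ are locally absolutely continuous, with derivative $X_Hc$ almost everywhere. In particular, $\rho$ solves Hamilton's equations wherever it lies in $\cP$.

We check that its collision times are isolated. Suppose the pair $\alpha$ collides at $t_0$. Near $t_0$, on the set $\{r_\alpha>0\}$, the vector $v_\alpha=r_\alpha^{-1}(r_\alpha^2\eta_\alpha)$ is locally absolutely continuous, and $e\cdot v_\alpha$ is strictly increasing by \eqref{eq:convex}. A second collision of $\alpha$ near $t_0$ would produce a component of $\{r_\alpha>0\}$ with $v_\alpha=0$ at both ends, which is impossible. Thus $\rho$ is a regularized trajectory.

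\step{5}{Conclusion}
Let $a\in C_c(\cD_{-t})$. Let $J$ be the interval between $0$ and $t$, and take $\Gamma\coloneqq\bigcup_{s\in J}\Xi^{-s}(\supp a)$. Regard functions supported in $O$ as functions on $\beta(O)\cup\{0\}$ that vanish at $0$.

Suppose $\gamma(t)\in\beta(\supp a)$ or $\gamma(0)\in\beta(\Xi^{-t}\supp a)$. By Proposition \ref{prop:flow}, $\rho$ follows $\Xi$ inside $\Gamma$ for as long as $\gamma\neq0$. Since $\beta(\Gamma)$ is compact and omits $0$, it does so on all of $J$. Hence $a(\gamma(t))=(a\circ\Xi^t)(\gamma(0))$ almost surely, and
\[
\int a\,d\mu_t=\int a\circ\Xi^t\,d\mu_0 .
\]
So for every sequence of unit vectors, the expectation of the difference of the two sides of (iv) tends to $0$ along a subsequence. The norm of an operator is at most twice its numerical radius, and (iv) follows.

Finally, each point of $\bP$ has a neighbourhood that some $\Xi^{-t}$ maps into $\cP$. With a partition of unity, (i), (ii) and (iv) therefore determine $\bOp$ modulo $o(1)$. \qed

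\subsection{Proof of Corollary \ref{cor:transport}}
The first assertion in (a) is Theorem \ref{theo:1}(iv). If $\mu_0(\cD_t)=1$, then $\Xi^t_*\mu_0$ has mass one, so it equals every subsequential limit $\mu_t$. A sequence $u_\hbar$ with regularized measure $\mu$ satisfies $\mu(\bP)=1$ exactly when $\limsup\|(1-\bOp(a))u_\hbar\|$ can be made arbitrarily small with $a\in C_c(\bP)$. Together with (iii), this gives the convergence of the densities.

For (b), note that $H$ is conserved and that the sets $\{|H|\leq C,\ |x|\leq C\}$ are compact in $\bP$. The speed is bounded outside a neighbourhood of the centres, so the flow is complete by Proposition \ref{prop:flow}.

Next let $\phi\in C_c^\infty(\Omega)$. Take chart cutoffs with $\chi=1$ on $\supp\phi$ and $\chi'=1$ on $\supp\chi$. For one particle, $G^{-1}=H^\sharp-W^\sharp+i$. By \eqref{eq:hardy}, $\hbar\|pu_\hbar\|$ is bounded, and hence so is $q\coloneqq G^{-1}\chi u_\hbar$. Lemma \ref{lem:adm} and \eqref{eq:identify} give
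\[
\phi u_\hbar=\phi G\chi'q=\bOp(\phi g)q+o(1).
\]
Since $\phi g\in C_0(\bP)$, a partition of unity and the tightness of the densities verify the above criterion for $\mu_0(\bP)=1$.

Part (c) is Sundman's argument \cite{S13}, which does not depend on the signs of the charges. Here $V$ is homogeneous of degree $-1$, and the three collision planes meet pairwise only at $0$. The angular momentum $L$ and the function $x\cdot\xi$ are continuous on $\bP$, and $L$ is conserved. Along a trajectory of energy $E$, the function $Q\coloneqq|x|^2$ is $C^1$ and satisfies
\[
\ddot Q=|\xi|^2+2E\geq|L|^2/Q+2E
\]
between collisions. Suppose $L\neq0$ and the lifetime $t_*$ is finite. As $Q-Et^2$ is convex, $Q$ has a limit in $[0,\infty]$ at $t_*$. If the limit were $0$, then $Q$ would be convex and decreasing near $t_*$. The quantity $\frac12\dot Q^2-|L|^2\log Q-2EQ$ would be nonincreasing and tend to $+\infty$, which is absurd.

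So $|x|$ is bounded below. Hence, for some $\delta>0$, at most one $r_\alpha$ is below $\delta$ at any time. While none is, $|\xi|$ is bounded. During an episode with $r_\alpha<\delta$, the complementary momentum $\zeta$ starts bounded and has bounded derivative, and $k_\alpha$ is then bounded by conservation of energy. It follows that $x$ is bounded as well. The trajectory stays in a compact subset of $\bP$, contradicting Proposition \ref{prop:flow}. \qed

\subsection{Proof of Proposition \ref{prop:triple}}
Let $\rho_0$ be given by $x_1=-x_2=e_1$ and $\xi_1=-\xi_2=-e_1$. The force vanishes on $\{x_2=-x_1\}$. So
\[
x_1(t)=-x_2(t)=(1-t)e_1+\epsilon e_2
\]
is a trajectory in $\cP$ for each $\epsilon\neq0$. As $\epsilon\to0$, its initial point tends to $\rho_0$, and $x_1(2)\to-e_1$.

By symmetry, the configurations $x_1=ae_1+be_2$, $x_2=-ae_1+be_2$ with $a>0$ form an invariant subsystem, which contains $\rho_0$. Its flow preserves $da\,db\,d\dot a\,d\dot b$ and the energy
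\[
\dot a^2+\dot b^2+\frac1{2a}-\frac1{2\sqrt{a^2+b^2}}.
\]
The potential is nonnegative. So at energy at most $2$ the speed is at most $\sqrt2$, and a trajectory can end only by reaching $a=0$.

For $\epsilon\leq1/8$, the set where $a\leq\epsilon$ and the energy is at most $2$ lies in $\{|b|\leq2a\}$, so it has volume $O(\epsilon^2)$. A trajectory that starts near $\rho_0$ and ends by time $2$ spends a time at least $\epsilon/\sqrt2$ in this set. By Fubini, the initial points of such trajectories have volume $O(\epsilon)$ for every $\epsilon$, hence volume zero. Therefore there are trajectories in $\cP$ on $[0,2]$ whose initial points tend to $\rho_0$ and whose positions at time $2$ converge to a point with $x_1\cdot e_1\geq0$.

For each of the two families of trajectories, apply Corollary \ref{cor:transport}(a) to coherent states at the initial points and extract a diagonal sequence. \qed

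\subsection{Proof of Theorem \ref{theo:2}}
\step{1}{Part \textup{(a)}}
Pass to a subsequence with regularized measure $\mu$. Since $U_\hbar(t)u_\hbar=e^{-itE_\hbar/\hbar}u_\hbar+o(1)$, we have $\mu_t=\mu$ for all $t$. So $\mu$ is invariant by Corollary \ref{cor:transport}, and it is carried by $\cP$ by \eqref{eq:nomass}. Testing the equation with $A_a$ shows that $H=E$ on $\supp\mu$.

Let $\phi$ be real, smooth, equal to $1$ near infinity, and supported where $V\geq E+\epsilon$ for some $\epsilon>0$. The identity
\[
\operatorname{Re}\langle(\hH-E_\hbar)u_\hbar,\phi^2u_\hbar\rangle=\tfrac12\|p\phi u_\hbar\|^2+\langle(V-E_\hbar)\phi u_\hbar,\phi u_\hbar\rangle-\tfrac{\hbar^2}2\big\||\nabla\phi|u_\hbar\big\|^2
\]
shows that $\phi u_\hbar\to0$. By Corollary \ref{cor:transport}(b), $\mu(\cP)=1$. Hence $\limsup\|(1-\Op(a_0))u_\hbar\|$ can be made arbitrarily small with $a_0\in C_c^\infty(\cP)$, and the convergence extends to all of $S(1)$.

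\step{2}{Short beams}
For the converse statements we average wave packets in time, a standard device (see for instance \cite{EN17}), and take convex combinations as in \cite{JZ99,L23}. Let $\Sigma'$ be the set of points of $\overline{\Sigma_E}\cap\cP$ with $\xi\neq0$, and let $\rho=(x_0,\xi_0)\in\Sigma'$. Near $x_0$, solve $H(x,\nabla S)=E$ with $\nabla S(x_0)=\xi_0$. Choose coordinates $(s,x')$ centred at $x_0$ in which the vector field $\nabla S$ is $\partial_s$, and write $dx=j^2\,ds\,dx'$.

Fix $L^2$-normalized functions $0\leq\phi_0\in C_c^\infty(-1,1)$ and $\phi_1\in C_c^\infty(\R^{d-1})$. For small $\tau$, put $\phi(s)\coloneqq\tau^{-1/2}\phi_0(s/\tau)$ and
\begin{equation}\label{eq:beam}
\psi^t\coloneqq e^{iS/\hbar}j^{-1}\phi(s-t)\,\hbar^{-(d-1)/8}\phi_1(\hbar^{-1/4}x'),\qquad|t|\leq2\tau,\qquad\psi\coloneqq\psi^0.
\end{equation}
The eikonal and transport equations hold exactly. So $(i\hbar\partial_t-\hH+E)\psi^t=O(\hbar^{3/2})$ and $(\hH-E)\psi=O(\hbar)$ in $L^2$. With $Y(t)\coloneqq e^{itE/\hbar}U_\hbar(t)$, it follows that
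\[
\langle Y(t)\psi,\psi\rangle\to\omega(t)\coloneqq\int\phi(s-t)\phi(s)\,ds\geq0\quad\text{for }|t|\leq2\tau,\qquad\int\omega=\tau\Big(\int\phi_0\Big)^2.
\]
The measure of $\psi$ is the image of $\phi(s)^2ds$ under $s\mapsto\Xi^s\rho$. By Corollary \ref{cor:transport}, for every $t\in\R$ the measure of $Y(t)\psi$ is a probability measure on $\Xi^{[t-\tau,t+\tau]}\rho$. Sequences whose measures are probability measures with disjoint compact supports are asymptotically orthogonal, also after applying $\bOp(a)$ to one of them.

\step{3}{Part \textup{(b)}}
Let $\rho\in\Sigma'$ be non-periodic, and let $\theta\in C_c^\infty(0,1)$ be real with $\|\theta\|_{L^2}=1$. Define
\[
u\coloneqq\Big(T\int\omega\Big)^{-1/2}\int\theta(t/T)Y(t)\psi\,dt.
\]
Integration by parts shows that $(\hH-E)u$ is given by the same formula with $\theta$ replaced by $-i\hbar\theta'/T$. As $\hbar\to0$, the pairing $\langle\bOp(a)Y(t)\psi,Y(t')\psi\rangle$ tends to $0$ if $|t-t'|>2\tau$. Otherwise it equals $a(\Xi^t\rho)\omega(t-t')$ up to an error that vanishes as $\hbar\to0$ and then $\tau\to0$, uniformly in $t,t'$ in the second limit. Taking the limits in this order, we get
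\[
\|u\|\to1,\qquad\frac{\|(\hH-E)u\|}{\hbar}\to\frac{\|\theta'\|_{L^2}}{T},\qquad\langle\bOp(a)u,u\rangle\to a_T(\rho)\coloneqq\frac1T\int\theta(t/T)^2a(\Xi^t\rho)\,dt.
\]

Let $\mu$ be an invariant probability measure, and fix a large $T$ and finitely many test functions $a$. The functions $a_T$ are continuous, and $\int a_T\,d\mu=\int a\,d\mu$. The non-periodic points of $\Sigma'$ are dense in $\overline{\Sigma_E}$, since a non-stationary orbit leaves $\Sigma'$ only at isolated times. They remain dense after removing finitely many orbit segments, because $\Sigma'$ is a manifold of dimension $2d-1>1$.

We can therefore approximate the integrals $\int a\,d\mu$ by a convex combination $\sum_l\lambda_la_T(\rho_l)$, where the $\rho_l\in\Sigma'$ are non-periodic and the segments $\Xi^{[-1,T+1]}\rho_l$ are disjoint. For the state $\sum_l\sqrt{\lambda_l}\,u_l$, all cross terms vanish in the limit. A diagonal argument with $T\to\infty$ gives an $o(\hbar)$-quasimode with regularized measure $\mu$. By Step 1, this proves (b).

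\step{4}{Part \textup{(c)}}
Now every orbit in $\overline{\Sigma_E}$ meets $\Sigma'$ and has minimal period $T_E=2\pi(-2E)^{-3/2}$. Take $\hbar\to0$ along the values for which $E$ is one of the eigenvalues \eqref{eq:spectrum}, and let $\Pi$ be the projection onto the eigenspace. Within distance $O(\hbar)$ of $E$, the other eigenvalues are $E+2\pi l\hbar/T_E+o(\hbar)$ with $l\in\mathbb Z\setminus\{0\}$. Since $(\hH-E)\psi=O(\hbar)$, the spectral theorem gives
\[
\Pi\psi=\frac1{T_E}\int_{-T_E/2}^{T_E/2}Y(t)\psi\,dt+o(1),\qquad\|\Pi\psi\|^2=\langle\Pi\psi,\psi\rangle\to\frac1{T_E}\int\omega>0.
\]
Every measure of the eigenfunctions $\Pi\psi/\|\Pi\psi\|$ is thus supported on the orbit of $\rho$. By Step 1 it is the invariant probability measure of that orbit. Linear combinations realize all finite convex combinations of orbit measures. These are dense among the invariant probability measures, and a diagonal argument concludes. \qed

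\section{Commutator estimates at a collision}\label{sec:comm}
In this section we prove that the operators \eqref{eq:gen} are admissible. The first two lemmas concern one pair. In them, $K=\frac12p^2-Z/r+w$ acts on $L^2(\R^d)$, and $\|\psi\|_K\coloneqq\|(K+i)\psi\|$. Constants in the stated estimates do not depend on $\hbar$. Besides the operators \eqref{eq:quant}, we use the truncated generator of dilations
\[
A\coloneqq\tfrac12(\vartheta y\cdot p+p\cdot y\vartheta).
\]

\begin{lem}\label{lem:elliptic}
Let $\psi\in D(K)$, and let $\phi$ be smooth and bounded with all its derivatives, with $\phi(0)=0$. Then
\begin{gather}
\hbar\|p\psi\|+\hbar\|r^{-1/2}\psi\|\leq C\|\psi\|_K,\qquad\|r^{-1/2}\psi\|\leq C(\|p\psi\|+\|\psi\|_K),\label{eq:ell1}\\
\|\phi p_j\psi\|+\|\phi p_jp_l\psi\|\leq C\|\psi\|_K.\label{eq:ell2}
\end{gather}
In particular, $A$ and the operators \eqref{eq:quant} are symmetric on $D(K)$, and uniformly bounded from $D(K)$ to $L^2$.
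\end{lem}
\begin{proof}
The quadratic form of $K$ gives
\begin{equation}\label{eq:energy}
\tfrac12\|p\psi\|^2=Z\|r^{-1/2}\psi\|^2+O(\|\psi\|_K^2).
\end{equation}
With \eqref{eq:hardy} and $Z\neq0$, this proves \eqref{eq:ell1}. Next,
\[
\tfrac12p^2(\phi\psi)=\phi K\psi+\phi(Z/r-w)\psi-i\hbar\nabla\phi\cdot p\psi-\tfrac{\hbar^2}2(\Delta\phi)\psi,
\]
and $\phi/r$ is bounded. So $\|p^2(\phi\psi)\|\leq C\|\psi\|_K$, and the Fourier transform gives the same bound for $p_j(\phi\psi)$ and $p_jp_l(\phi\psi)$. Commuting $\phi$ to the left and using \eqref{eq:ell1} proves \eqref{eq:ell2}.
\end{proof}

For symmetric operators $P,Q$ we interpret commutators as forms:
\[
\langle[P,Q]\psi,\varphi\rangle\coloneqq\langle Q\psi,P\varphi\rangle-\langle P\psi,Q\varphi\rangle.
\]

\begin{lem}\label{lem:comm}
Let $\widetilde W\in C_c^\infty(\R^d;\R)$, and let $\widehat c$ be one of the operators \eqref{eq:quant}. For $\psi,\varphi\in D(K)$,
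\begin{align}
\big|\langle[K+\widetilde W,\widehat c\,]\psi,\varphi\rangle\big|&\leq C\hbar\big(\|\psi\|_K+\|p\psi\|\big)\|\varphi\|_K,\label{eq:comm}\\
\tfrac i\hbar\langle[K+\widetilde W,A]\psi,\psi\rangle&=\tfrac12\|p\psi\|^2+O(\|\psi\|_K^2).\label{eq:virial}
\end{align}
The constants depend on $\widetilde W$ only through its $C^2$ norm.
\end{lem}
\begin{proof}
If $\widehat c=K$, the commutator is $i\hbar\nabla\widetilde W\cdot p+\frac{\hbar^2}2\Delta\widetilde W$, and \eqref{eq:comm} is immediate. For the other operators we first show that the origin contributes nothing.

\step{1}{A core}
We factor out Kato's cusp \cite{K57}. Let $\kappa\coloneqq2Z/((d-1)\hbar^2)$. Let $\mathsf r$ equal $r$ near $0$, be smooth away from $0$, and be constant near infinity. Near $0$,
\[
e^{\kappa\mathsf r}Ke^{-\kappa\mathsf r}=\tfrac12p^2+\hbar^2\kappa\,\partial_r-\tfrac12\hbar^2\kappa^2+w.
\]
The conjugated operator thus differs from $\frac12p^2$ by a first-order operator with bounded coefficients. Hence $D(K)=e^{-\kappa\mathsf r}H^2(\R^d)$, and $e^{-\kappa\mathsf r}C_c^\infty(\R^d)$ is a core. By Lemma \ref{lem:elliptic}, it suffices to treat $\psi,\varphi$ in this core.

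Fix $\hbar$. Near the origin, $\psi$ is Lipschitz, $K\psi$ is bounded, and $\nabla K\psi=O(1/r)$. The functions $A\psi$ and $\widehat c\,\psi$ are Lipschitz there as well. This needs checking only for $\widehat R_j$. Since $\sum_me_{lm}y_m=\frac12(y_jy_l-r^2\delta_{jl})$, we have near $0$
\[
\widehat R_je^{-\kappa r}=\Big(\frac{(d-1)\hbar^2\kappa}2-Z\Big)\frac{y_j}re^{-\kappa r}=0.
\]
For $\psi=e^{-\kappa r}\phi$, the remaining terms of $\widehat R_j\psi$ are $e^{-\kappa r}$ times either smooth functions or the Lipschitz functions $e_{lm}y_l\,\partial_m\phi/r$.

Now integrate by parts on $\{r>\epsilon\}$. The top-order coefficients of $A$ and $\widehat c$ are $O(r)$ whenever these operators contain derivatives. So all boundary integrands are bounded, and the boundary terms are $O(\epsilon^{d-1})$. The commutators may therefore be computed as differential operators on $y\neq0$.

\step{2}{The commutators}
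For $\widehat y_j$, the commutator is $\hbar$ times a first-order operator in $p$ with bounded coefficients. For $\widehat{r^2\eta_j}$, it is $\hbar$ times the sum of such an operator and terms $\phi p_lp_m$ with $\phi(0)=0$; here we use that $r^2\nabla(-Z/r+w)$ is bounded near $0$. Both cases follow from Lemma \ref{lem:elliptic}.

For $\widehat R_j$, Pauli's identity shows that $[\frac12p^2-Z/r,\widehat R_j]$ is $\hbar$ times a third-order operator in $p$ whose coefficients are smooth, uniformly bounded with their derivatives, and compactly supported in $y\neq0$. Moving one derivative onto $\varphi$ and using \eqref{eq:ell2} bounds its form by $C\hbar\|\psi\|_K\|\varphi\|_K$. With $\tilde w\coloneqq w+\widetilde W$, the remaining term is
\[
[\tilde w,\widehat R_j]=2i\hbar\sum_{l,m}\vartheta e_{lm}(\partial_l\tilde w)p_m+\hbar^2\sum_{l,m}\partial_l(\vartheta e_{lm}\partial_m\tilde w)=\hbar\,O(1)\,p+\hbar^2O(r^{-1}).
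\]
Its form is at most $C\hbar\|p\psi\|\|\varphi\|+C\hbar^2\|r^{-1/2}\psi\|\|r^{-1/2}\varphi\|$. By \eqref{eq:ell1}, this proves \eqref{eq:comm}.

Finally, $\frac i\hbar[K+\widetilde W,A]=p^2-Z/r+\sum_{l,m}p_l\phi_{lm}p_m+O(1)$, where the $\phi_{lm}$ are bounded and vanish near $0$. Now \eqref{eq:ell2} and \eqref{eq:energy} give \eqref{eq:virial}.
\end{proof}

We return to a chart and the notation of \S\ref{subsec:local}. Let $\cG\subset D(H^\sharp)$ be the range of $G$, which is also the range of $G^*$, with the norm $\|G^{-1}\cdot\|$. Its dual $\cG'$ has the norm $\|G\cdot\|$. The space $\cG$ is the Hilbert tensor product of the one-pair domains $D(K_\alpha)$. Operators in different variables commute on finite sums of products, which are dense in $\cG$. Integrating Lemma \ref{lem:comm} over the other variables, we get for $\psi,\varphi\in\cG$
\begin{equation}\label{eq:commfull}
\begin{gathered}
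\big|\langle[H^\sharp,\widehat c\,]\psi,\varphi\rangle\big|\leq C\hbar\big(\|\psi\|_\cG+\|p\psi\|\big)\|\varphi\|_\cG,\\
\tfrac i\hbar\langle[H^\sharp,A_\alpha]\psi,\psi\rangle=\tfrac12\|p_\alpha\psi\|^2+O(\|\psi\|_\cG^2),
\end{gathered}
\end{equation}
where $A_\alpha$ is $A$ in the variable $y_\alpha$, $\alpha\in\cI$. The first estimate also holds for $\widehat z_j$, $\widehat\zeta_j$ and $\widehat1$, by direct computation. Moreover $\|p_0\psi\|\leq C\|\psi\|_\cG$. Write $\mathscr L\coloneqq\partial_t+\frac i\hbar H^\sharp$.

\begin{lem}\label{lem:smoothing}
Suppose $q$ is bounded in $L^\infty(J;L^2)$ and $\mathscr Lq$ is bounded in $L^2(J;\cG')$. Let $\psi=Gq$ or $\psi=G^*q$. Then $\|\mathscr L\psi\|_J$, $\|p\psi\|_J$ and $\|r_\alpha^{-1/2}\psi\|_J$, $\alpha\in\cI$, are bounded.
\end{lem}
\begin{proof}
We treat $\psi=Gq$; the other case is identical. Write $\ad_\alpha\coloneqq[K_\alpha,\cdot\,]$. Apply the resolvent identity $G_\alpha T=(T-G_\alpha\ad_\alpha T)G_\alpha$ for one index after another. This gives
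\[
GW^\sharp=\sum_S(-1)^{|S|}\Big(\prod_{\alpha\in S}G_\alpha\Big)\Big(\Big(\prod_{\alpha\in S}\ad_\alpha\Big)W^\sharp\Big)G,
\]
where $S$ runs over all sets of indices. The term $S=\emptyset$ is $W^\sharp G$.

For $S\neq\emptyset$, fix $\alpha_0\in S$. The potentials $V_\alpha$ drop out of the iterated commutator, because each index occurs only once. So this commutator is $\hbar$ times a sum of terms of the following form: on the left, at most one component of $\hbar p_\alpha$ for each $\alpha\in S\setminus\{\alpha_0\}$; in the middle, a uniformly bounded function; on the right, at most one component of $p_{\alpha_0}$. The operators $G_\alpha\hbar p_\alpha$ are uniformly bounded, by \eqref{eq:ell1} and duality. Hence
\[
\|[W^\sharp,G]q\|\leq C\hbar\big(\|\psi\|+\|p\psi\|\big).
\]
Since $\mathscr L\psi=G\mathscr Lq+\frac i\hbar[W^\sharp,G]q$, we obtain
\begin{equation}\label{eq:boot}
\|\mathscr L\psi\|_J\leq C(1+\|p\psi\|_J).
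\end{equation}

For fixed $\hbar$ the right side is finite, so $\psi\in H^1(J;L^2)\cap L^\infty(J;\cG)$. Mollification in time then justifies
\[
\frac d{dt}\langle A_\alpha\psi,\psi\rangle=\tfrac i\hbar\langle[H^\sharp,A_\alpha]\psi,\psi\rangle+2\operatorname{Re}\langle\mathscr L\psi,A_\alpha\psi\rangle.
\]
Both $\|\psi\|_\cG$ and $\|A_\alpha\psi\|$ are uniformly bounded. Integrate over $J$, sum over $\alpha\in\cI$, and use \eqref{eq:commfull} and \eqref{eq:boot}. The result is $\|p\psi\|_J^2\leq C(1+\|p\psi\|_J)$, so $\|p\psi\|_J$ is bounded. The other two bounds follow from \eqref{eq:boot} and \eqref{eq:ell1}.
\end{proof}

We can now prove the fact used in \S\ref{subsec:proof1}.

\begin{lem}\label{lem:adm}
Let $\chi$ be a chart cutoff, let $\phi\in C_c^\infty(\Omega)$, and let $c$ be a chart coordinate or $1$. Then $\phi G\chi$ and $\phi G^*\widehat c\,G\chi$ are admissible, with symbols $\phi g\chi$ and $\phi|g|^2c\chi$.
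\end{lem}
\begin{proof}
Both families are uniformly bounded by Lemma \ref{lem:elliptic}. By \eqref{eq:chart}, multiplication by $\phi$ maps $D(H^\sharp)$ into $D(\hH)$, and
\begin{equation}\label{eq:local}
\hH\phi\varphi=\phi H^\sharp\varphi+\tfrac12[p^2,\phi]\varphi.
\end{equation}

\step{1}{Waves}
Let $u$ be a wave. For $\alpha\in\cI$, the gradient $\nabla_{y_\alpha}\chi$ vanishes near $y_\alpha=0$. So \eqref{eq:ell2} gives $\|[p^2,\chi]\varphi\|\leq C\hbar\|\varphi\|_\cG$. Testing the equation for $u$ against $\chi\varphi$, $\varphi\in\cG$, and using \eqref{eq:local}, we see that $\mathscr L(\chi u)$ is bounded in $L^2(J;\cG')$. Thus Lemma \ref{lem:smoothing} applies to $\psi\coloneqq G\chi u$.

Next, $\widehat c\,\psi$ is bounded in $L^\infty(J;L^2)$, and for $\varphi\in\cG$,
\[
\langle\mathscr L(\widehat c\,\psi),\varphi\rangle=\langle\mathscr L\psi,\widehat c\,\varphi\rangle+\tfrac i\hbar\langle[H^\sharp,\widehat c\,]\psi,\varphi\rangle.
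\]
By \eqref{eq:commfull} and the bounds on $\|\mathscr L\psi\|_J$ and $\|p\psi\|_J$, the family $\mathscr L(\widehat c\,\psi)$ is bounded in $L^2(J;\cG')$. So Lemma \ref{lem:smoothing} also applies to $G^*\widehat c\,\psi$.

Let $\psi'$ be either $\psi$ or $G^*\widehat c\,\psi$. By \eqref{eq:local}, $\phi\psi'$ has source $\phi\mathscr L\psi'+\frac i{2\hbar}[p^2,\phi]\psi'$. This is bounded in $L^2(J\times\R^n)$, so $\phi\psi'$ is a wave. It is supported in a fixed compact subset of $\Omega$. The bounds on $\|p\psi'\|_J$ and $\|r_\alpha^{-1/2}\psi'\|_J$ show that its squared norm is $O(L^{-2})$ at momenta above $L$, and $O(\delta)$ in $\{r_\alpha<\delta\}$. Hence it is tight.

\step{2}{Symbols}
Let $a\in C_c^\infty(\cP)$ be supported over $\Omega$, and let $\tilde\chi\in C_c^\infty(\Omega)$ be a cutoff as in \eqref{eq:smooth}. On $\supp\tilde\chi$, the operators $\widehat c$ and $G^{-1}$ are semiclassical differential operators with smooth coefficients and principal symbols $c$ and $1/g$. So the calculus gives
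\[
\Op(a)\tilde\chi\,\widehat c=\Op(acg)\tilde\chi\,G^{-1}+O_{L^2\to L^2}(\hbar).
\]
Multiply on the right by $G$ and remove $\tilde\chi$, using that $\widehat c\,G$ is uniformly bounded. We obtain $\Op(a)\widehat c\,G=\Op(acg)+o(1)$. In the same way, $\Op(a)G^*=\Op(a\overline g)+o(1)$. Composing these identities with the multiplications by $\phi$ and $\chi$ gives the stated symbols.
\end{proof}

\end{document}
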